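\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathfrak T}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks

\title{\bf Sharp $L^p\to L^q$ bounds for maximal functions related to mixed homogeneous and analytic hypersurfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We determine, up to its boundary, the region of $L^p\to L^q$ boundedness of the local maximal operator along the graph of $\Phi+c$. Here $c$ is any constant and $\Phi$ is any mixed homogeneous polynomial in two variables whose Hessian determinant is not identically zero. For homogeneous $\Phi$ this enlarges the region found by Li and Wang and closes the gap in their theorem. For analytic graphs with a nondegenerate Newton polygon we show that the region is determined, up to its boundary, by testing on ellipsoids. The same estimates prove the analytic case of a conjecture of Buschenhenke, Ikromov and M\"uller on the critical exponent of the global maximal operator.

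\tableofcontents

\section{Introduction}

Given a real function $\phi$ of two variables, a constant $c$, and $0\le\eta\in C_0^\infty(\R^2)$ with $\eta(0)>0$, consider the averages
\[
A_tf(y)=\int_{\R^2} f\bigl(y-t(x,\phi(x)+c)\bigr)\eta(x)\,dx,\qquad y\in\R^3,
\]
and the maximal operators
\[
\M f=\sup_{t>0}|A_tf|,\qquad \M_{loc}f=\sup_{1\le t\le 2}|A_tf|.
\]
We write $X=1/p$, $Y=1/q$ and $H\phi=\det D^2\phi$. If $H\phi$ has no zeros, then by Schlag--Sogge \cite{SS} the operator $\M_{loc}$ maps $L^p$ to $L^q$ for $(X,Y)$ in
\[
\Delta_0=\{0<Y\le X<3Y,\ X<2/3,\ 2X-Y<1\}.
\]
The vertices of $\Delta_0$ are $O_1=(0,0)$, $O_2=(\frac23,\frac23)$, $O_3=(\frac23,\frac13)$ and $O_4=(\frac35,\frac15)$.

When $H\phi$ has zeros, most results concern $p=q$. For analytic surfaces whose tangent planes avoid the origin, the critical exponent of $\M$ was found by Ikromov--Kempe--M\"uller \cite{IKM}, Buschenhenke--Dendrinos--Ikromov--M\"uller \cite{BDIM1} and Buschenhenke--Ikromov--M\"uller \cite{BIM}, apart from one exceptional class. A prototype of that class was treated in \cite{BDIM2}. For mixed homogeneous surfaces through the origin the critical exponent was found by Buschenhenke--Li--M\"uller--Wang \cite{BLMW}; see \cite{LW2} for the case $H\phi\equiv0$.

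For $p<q$, the single average $A_1$ over a mixed homogeneous polynomial surface was studied by Dendrinos--Zimmermann \cite{DZ} and Schwend \cite{Sch}. Li and Wang \cite{LW} studied $\M_{loc}$ for homogeneous polynomials $\phi$. Their sufficient and necessary conditions agree up to the boundary, except when $c=0$ and $H\phi$ vanishes on a line on which $\phi$ does not. They proposed the mixed homogeneous case for later work. We settle both questions.

\subsection{$L^p\to L^q$ estimate for mixed homogeneous hypersurfaces}

Let $0<\kappa_1,\kappa_2<1$, $D_\rho x=(\rho^{\kappa_1}x_1,\rho^{\kappa_2}x_2)$ and $d=1/(\kappa_1+\kappa_2)$. Let $\Phi$ be real-analytic on $\R^2\setminus\{0\}$, with $\Phi(D_\rho x)=\rho\Phi(x)$ for $\rho>0$ and $H\Phi\not\equiv0$. The scaling at the origin gives the condition
\begin{equation}\label{O}
(d+1)(X-Y)<1\quad\text{if } c=0,\qquad\qquad (d+1)X-Y<1\quad\text{if } c\ne0 .
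\end{equation}
The zeros of $H\Phi$ form finitely many orbits $\Gamma=\{D_\rho x^0:\rho>0\}$. Each orbit contributes further conditions. Our classification of the orbits is close to those in \cite{LW,BLMW}.

\subsubsection{Type A: $\nabla\Phi$ vanishes along $\Gamma$}
By Euler's identity, $\Phi$ vanishes along $\Gamma$ to some order $n\ge2$.

We say that $\Gamma$ is of Type A1 if it is a half-line. After a linear change of variables, $\Gamma$ is then the positive $x_1$-axis and $\Phi=ax_1^\iota x_2^n+O(x_2^{n+1})$ near $\Gamma$, with $a\neq0$. As in \cite{BLMW}, we assume
\begin{equation}\label{ass}
\iota\notin\{0,1-n\}.
\end{equation}
The condition attached to $\Gamma$ is
\begin{equation}\label{A1}
(n+1)(X-Y)<1\quad\text{if } c=0,\qquad\qquad (n+1)X-Y<1\quad\text{if } c\neq0 .
\end{equation}

If $\Gamma$ is curved, it is of Type A2. The condition is $nX<1$ if $c\ne0$, and
\begin{equation}\label{A2}
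n(X-Y)<1+\min\Bigl\{0,\ \frac{1-3X+Y}{2},\ 1-2X,\ 2Y-X\Bigr\}\quad\text{if } c=0.
\end{equation}

\subsubsection{Type B: $\nabla\Phi$ does not vanish along $\Gamma$}
Let $n-2\ge1$ be the order of vanishing of $H\Phi$ along $\Gamma$. We say that $\Gamma$ is of
\begin{itemize}
\item Type B1 if $\kappa_1=\kappa_2$, or if $\partial_1\Phi\,\partial_2\Phi=0$ on $\Gamma$;
\item Type B2 if it is not of Type B1 and $\Phi=x\cdot\nabla\Phi$ on $\Gamma$;
\item Type B3 otherwise.
\end{itemize}
The tangent planes along $\Gamma$ envelop a cylinder, a cone and a tangent developable, respectively. The conditions are taken from the list
\begin{align}
(3n+2)X-(n+2)Y&<n+2,\label{b1}\\
(2n+1)X-Y&<n+1,\label{b2}\\
(3n+3)X-(n+1)Y&<n+3,\label{b3}\\
(n+1)X-(2n+1)Y&<1,\label{b4}\\
(4n+2)X-(3n+6)Y&<n+2,\label{b5}\\
(3n+2)X-3nY&<n+2,\label{b6}
\end{align}
according to the following table.
\begin{center}
\begin{tabular}{c|c|c|c}
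B1 & B2, $c\ne0$ & B2, $c=0$ & B3\\ \hline
\eqref{b1}, \eqref{b2}, \eqref{b4} & \eqref{b1}, \eqref{b3}, \eqref{b4} & \eqref{b6} & \eqref{b1}, \eqref{b3}, \eqref{b5}
\end{tabular}
\end{center}

\begin{theorem}\label{main}
Let $\phi=\Phi$ be as above and $c\in\R$. Let $\mathcal P$ be the set of $(X,Y)\in\Delta_0$ that satisfy \eqref{O} and the conditions attached to every orbit of zeros of $H\Phi$.

(1) $\M_{loc}$ is bounded from $L^p$ to $L^q$ if $(X,Y)\in\mathcal P$.

(2) It is unbounded if $(X,Y)\notin\overline{\mathcal P}$.
\end{theorem}

The theorem covers every mixed homogeneous polynomial with $H\Phi\not\equiv0$. Indeed, for a polynomial, $\kappa_i\ge1$ or $\iota=0$ would make $\Phi$ a linear form plus a function of one variable, and $\iota<0$ is impossible. The polynomials with $H\Phi\equiv0$ give planes and cylinders \cite{LW2}. For $c=0$ the diagonal of $\mathcal P$ reproduces the critical exponent of \cite{BLMW}.

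For homogeneous polynomials, the case left incomplete in \cite{LW} has the following answer.

\begin{corollary}\label{hom}
Let $\Phi$ be a homogeneous polynomial of degree $m$ with $H\Phi\not\equiv0$, and let $c=0$. Let $h_\Phi$ be the maximum of $m/2$ and the multiplicities of the real linear factors of $\Phi$. Suppose that there are orbits of Type B, and let $M$ be the largest $n$ among them. Then $\mathcal P$ is given by
\[
0<Y\le X<3Y,\qquad (h_\Phi+1)(X-Y)<1,
\]
\[
(3M+2)X-(M+2)Y<M+2,\qquad (2M+1)X-Y<M+1 .
\]
\end{corollary}

To see this, note that all orbits are of Type A1 or B1, and that \eqref{b1} and \eqref{b2} become stronger as $n$ grows. They imply $X<2/3$ and $2X-Y<1$. Also $n\le m$ by \cite{LW}, so \eqref{b4} follows from \eqref{O} and the identity $(n+1)X-(2n+1)Y=(\frac n2+1)(X-Y)+\frac n2(X-3Y)$.

The line $(2M+1)X-Y=M+1$ passes through the vertex $P_2=(\frac{M+1}{2M},\frac{M+1}{2M})$ of \cite{LW}, and has their next vertex $P_3$ strictly on its admissible side. So the region of \cite{LW} is enlarged for every $\Phi$ in Corollary \ref{hom}, and their necessary condition $X\le\frac{M+1}{2M}$ is strengthened. For $\Phi=x_1^6+x_2^6$, for example, the point $(\frac{11}{20},\frac25)$ is new.

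\subsection{$L^p\to L^q$ estimate for analytic hypersurfaces}

Now let $\phi\not\equiv0$ be real-analytic near the origin, with $\phi(0)=0$ and $\nabla\phi(0)=0$. We call $\phi$ \emph{nondegenerate} if
\begin{itemize}
\item for each compact edge of its Newton polygon, the sum of the Taylor terms on that edge has no critical point in $(\R\setminus\{0\})^2$; and
\item $\phi$ is not a unit times a power of $x_1$ or of $x_2$.
\end{itemize}
By Schulz's normal form \cite{Schulz}, every convex $\phi$ whose graph contains no line segment is nondegenerate after a rotation.

Boundedness of $\M_{loc}$ from $L^p$ to $L^q$ implies the two testing conditions
\begin{equation}\label{tests}
\|\M_{loc}\mathbf 1_E\|_q\le C|E|^{1/p},\qquad \int_E|A_{t(y)}f(y)|\,dy\le C|E|^{1-1/q}\|f\|_p ,
\end{equation}
for all ellipsoids $E\subset\R^3$ and all affine functions $t:E\to[1,2]$. For $p=q$, testing on ellipsoids was proposed in \cite{BIM}. The conditions \eqref{tests} force $p\le q\le 3p$. They are sufficient up to the boundary.

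\begin{theorem}\label{analytic}
Let $\phi$ be nondegenerate and $c\in\R$. Suppose that \eqref{tests} holds for some $p\le q<3p$ and some $\eta$ with $\eta(0)>0$. Then, for every cut-off supported in a sufficiently small neighborhood of the origin, $\M_{loc}$ is bounded from $L^{p/\vartheta}$ to $L^{q/\vartheta}$ for all $0<\vartheta<1$.
\end{theorem}

\subsection{$L^p$-estimate of the global maximal operator}

We recall the exceptional class $\mathcal A^e_{n-1}$, $n\ge4$, of \cite{BIM}, with the two variables interchanged. For $\phi$ in this class, $\phi=c_1x_1^2+c_2x_2^n$ plus terms of higher degree for the weights $(\frac12,\frac1n)$. Moreover, there are an integer $k\ge2$ and an analytic function $\omega$ with $\omega(0)=0$ such that
\begin{equation}\label{exc}
\phi(x_1,\omega(x_1)+z)-\phi(x_1,\omega(x_1))=c_2z^n+c_3zx_1^k+\cdots,\qquad c_1c_2c_3\neq0 .
\end{equation}
The dots are terms of higher degree when $z$ has weight $\frac1n$ and $x_1$ has weight $\frac{n-1}{nk}$. (The definition in \cite{BIM} allows $z$ to be multiplied by a unit, which changes only the constants.) The effective multiplicity is $n_e=n-\frac{n-1}k$.

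\begin{theorem}\label{global}
Let $\phi$ be analytic of class $\mathcal A^e_{n-1}$, let $c=1$, and let $\eta$ be supported sufficiently near the origin. Then $\M$ is bounded on $L^p$ for
\[
p>p_0:=\max\Bigl\{\frac32,\ \frac{2n_e}{n_e+1}\Bigr\}.
\]
\end{theorem}

The condition $p\ge p_0$ is necessary by \cite{BIM}. Thus Theorem \ref{global} completes the proof of Conjecture 1 of \cite{BIM} for analytic surfaces. Together with \cite{IKM,BDIM1,BIM}, it gives the critical exponent at every point of an analytic surface in $\R^3$ whose tangent planes avoid the origin.

Two questions are left open here. We do not decide boundedness on the boundary of the regions off the diagonal, or at the critical exponent. We also do not prove Theorem \ref{analytic} for all analytic $\phi$. The function $(x_2-x_1^2)^n+x_1^{2n+1}$, for instance, is not covered.

\subsection{Organization of this paper}
Section \ref{s2} estimates a model operator attached to a thin strip on which the surface is almost developable. In Section \ref{s3} we cut the surface into such strips and prove Theorem \ref{main}(1). Section \ref{s4} shows that the bounds for a strip are attained by the tests \eqref{tests}, and proves Theorem \ref{main}(2). Theorems \ref{analytic} and \ref{global} are proved in Section \ref{s5}. The appendix passes from $\M_{loc}$ to $\M$.

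\medskip\noindent\textbf{Conventions}: Implied constants are independent of all dyadic parameters. We write $F\lessapprox G$ for $F\le C_\eps\lambda^{C\eps}G$, where $\lambda$ is the frequency and $\eps>0$ is arbitrarily small. A function \emph{has size} $a\ge0$ if its modulus is $\sim a$ and all its derivatives are $O(a)$. The interval $2I$ is the concentric double of $I$. Divided differences are written $F[s_1,\dots,s_j]$.

An operator norm without subscript is the $L^p\to L^q$ norm. We write $\M_\mu$ for the local maximal operator of a measure $\mu$. For an invertible linear map $L$,
\begin{equation}\label{lin}
\|\M_{L_*\mu}\|=|\det L|^{Y-X}\|\M_\mu\|.
\end{equation}

\section{$L^p\to L^q$ estimate for the model operator}\label{s2}

Let $\phi$ vary in a bounded subset of $C^\infty$ on a small disc, with $|\partial_{11}\phi|\sim1$. We use the partial Legendre transform, as in \cite{IKM,BIM}. Take $s=\partial_1\phi(x)$ and $u=x_2$ as coordinates, and put $\psi(s,u)=\phi(x)-sx_1$. The graph is parametrized by $P(s,u)=(-\psi_s,u,\psi-s\psi_s)$, and
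\[
\psi_u=\partial_2\phi,\qquad \psi_{ss}=-1/\partial_{11}\phi,\qquad \psi_{uu}=H\phi/\partial_{11}\phi .
\]

Let $\mu$ be a smooth compactly supported measure on the graph. Decompose dyadically in $\xi_3$ and apply stationary phase in $x_1$. Then $\hat\mu$ is a Schwartz function plus a sum, over large dyadic $\lambda$, of multipliers
\begin{equation}\label{m}
m(\xi)=\lambda^{-1/2}\int e^{-i(\xi_2u+\xi_3\psi(s,u))}\,a(s,u,\xi_3/\lambda)\,du,\qquad s=-\xi_1/\xi_3 .
\end{equation}
The amplitudes $a$ are bounded in $C_0^\infty$ and supported where $|\xi_3|\sim\lambda$. By symmetry we only treat $\xi_3>0$. For $v\in\R^3$ put
\[
\M_{m,v}f(y)=\sup_{1\le t\le2}|m(tD)f(y-tv)|.
\]
For $F(y,t)$ with compact support in $t$ we have
\begin{equation}\label{sob}
\bigl\|\sup\nolimits_t|F|\bigr\|_{L^q(\R^3)}\lesssim\|F\|_{L^q(\R^4)}^{1-Y}\|\partial_tF\|_{L^q(\R^4)}^Y .
\end{equation}
So the Schwartz part of $\hat\mu$ contributes $O((1+|v|)^Y)$ for all $p\le q$.

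\begin{definition}\label{strip}
Let $I,V$ be bounded intervals of fixed length, $0<b\le1$, $0<\delta\lesssim b^3$ and $w=\delta/b$. Write $u=r(s)+bz$. The set $\{P(s,u):s\in I,\ z\in V\}$ is a \emph{strip} of width $b$ and thickness $\delta$ if the following hold for $(s,z)\in2I\times2V$.
\begin{itemize}
\item[(S1)] $\psi(s,u)=\tau(s)+u\gamma(s)+\delta\Psi(s,z)$, where $r,\tau,\gamma,\Psi$ are bounded in $C^\infty$.
\item[(S2)] $|\tau''+r\gamma''|\sim1$. Moreover, in terms of the other constants, $I$ is short, and $b$ is small unless $\gamma=0$.
\item[(S3)] $\gamma''$ has size $\alpha$, and $\gamma''\tau'''-\gamma'''\tau''$ has size $\beta$.
\end{itemize}
A \emph{strip multiplier} is a multiplier \eqref{m} whose amplitude has the form $a(s,z,\xi_3/\lambda)$, with $a$ bounded in $C^\infty$ and supported in $I\times V\times[\frac12,2]$. We require $\Lambda:=\lambda\delta\gtrsim1$, and either $\Lambda\sim1$ or $|\Psi_{zz}|\sim1$ on $2I\times2V$.
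\end{definition}

By (S2), $|\tau''(s)+u\gamma''(s)|\sim1$ for $s\in2I$ and all $u$ within $O(b)$ of $r(2I)$. Fix $u_0\in r(I)$, and put $\tilde\tau=\tau+u_0\gamma$ and $g=\gamma''/\tilde\tau''$. Then $|g|\sim\alpha$, $|g'|\sim\beta$, and $\beta\lesssim\alpha\lesssim1$. Two angular scales will matter:
\[
\theta_0=\min\{1,(w/\alpha)^{1/2}\},\qquad \theta_1=\min\{1,(w/\beta)^{1/3}\},\qquad \delta^{1/2}\lesssim\theta_0\lesssim\theta_1 .
\]
Define
\begin{align*}
\K_0&=b^{1-X+Y}\delta^Y,\\
\K_1(\theta)&=b^{1-X+Y}\delta^{1-2X+Y}\theta^{X+Y-1},\\
\K_2(\theta)&=b^{1-X+Y}\delta^{3Y-X}\theta^{1-X-3Y}\min\{1,\theta_1/\theta\}^{3Y}.
\end{align*}
At $\theta=\delta^{1/2}$ both $\K_1$ and $\K_2$ are comparable to $K:=b^{1-X+Y}\delta^{(1-3X+3Y)/2}$. Put
\[
\K=\max\{K,\ \K_1(\theta_0),\ \K_2(\theta_1),\ \K_2(1)\}.
\]

\begin{theorem}\label{model}
Let $m$ be a strip multiplier and $v=(0,v_2,v_3)$, where $v_2=0$ unless $\gamma=0$. Put
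\[
R=\delta^{-1}\|\tau+v_3\|_{C^N}+b^{-1}(1+|v_2|),
\]
with $N$ large. For every $(X,Y)\in\Delta_0$ and $\eps>0$ there is $\eps'>0$ such that
\[
\|\M_{m,v}\|\lesssim\Lambda^{-\eps'}\delta^{-\eps}R^Y(\K_0+\K).
\]
\end{theorem}

\begin{remark}\label{vertex}
Suppose that $b$ is small, $v_2=0$, and $\tau+v_3$ has size $O(w)$. Then $R\sim1/b$, and (S2) forces $\alpha\sim|r|\sim1$. We claim that on $\overline{\Delta_0}$
\[
R^Y(\K_0+\K)\lesssim R^YK+b^{1/6}.
\]
First, $b^{-Y}\K_0\le b^{1-X}\le b^{1/3}$. Next, $\K_2\lesssim K$ if $X+3Y\ge1$, and otherwise $b^{-Y}\K_2\lesssim b^{1-X}$. Finally, $\K_1(\theta_0)\lesssim K$ if $X+Y\le1$. Otherwise $X-Y\le\frac13$, and
\[
b^{-Y}\K_1(\theta_0)\sim b^{(3-3X-Y)/2}\delta^{(1-3X+3Y)/2}\lesssim b^{1/6}.
\]
\end{remark}

\noindent$\bullet$ \textbf{Sketch of the proof:} We reduce to a space-time estimate and apply the decomposition of Bourgain--Guth \cite{BG} in the variable $s$. For $X\ge2Y$ we use bilinear $L^2$ estimates, in the spirit of \cite{SS,Lee}. At $O_2$ we use the trilinear restriction theorem, as Lee--Vargas \cite{LV} did for the cone multiplier. The local $L^2$ averages in that step are modelled on the wave envelopes of Guth--Wang--Zhang \cite{GWZ}. Related fixed-time estimates were obtained from \cite{GWZ} in \cite{BDIM2}. Interpolation gives the remaining exponents.

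\subsection{Proof of Theorem \ref{model}}

Let $\chi\in C_0^\infty(\frac12,4)$ equal $1$ on $[1,2]$, and put $Uf(y,t)=\chi(t)\,m(tD)f(y)$. We regard $U$ as a map from $L^p(\R^3)$ to $L^q(\R^4)$.

\medskip\noindent\textbf{Step 1: the multiplier.} Put
\[
\sigma=-\xi_2/\xi_3,\qquad \zeta=(\sigma-\gamma(s))/w,\qquad A=b\lambda^{-1/2}\Lambda^{-1/2}.
\]
By (S1), the phase in \eqref{m} is $-\xi_3[\tau-w\zeta r+\delta(\Psi(s,z)-\zeta z)]$. Stationary phase in $z$ gives
\begin{equation}\label{asym}
m(\xi)=Ae^{-i\xi_3\Theta(s,\zeta)}\tilde a(s,\zeta,\xi_3/\lambda),\qquad \Theta=\tau(s)-w\zeta r(s)+\delta\Psi^*(s,\zeta),
\end{equation}
with $\tilde a$ in a bounded set of Schwartz functions.

If $\Lambda\sim1$, we take $\Psi^*=0$. Otherwise $\Psi^*$ is smooth with bounded support, and it equals the critical value of $\Psi(s,z)-\zeta z$ whenever the critical point lies in $\frac32V$. For all other $(s,\zeta)$, the function $\tilde a$ and its derivatives are $O(\Lambda^{-N})$.

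We truncate $m$ smoothly to $|\zeta|\lesssim\lambda^\eps$. The error is $O(\lambda^{-N})$ in every Schwartz seminorm, and we ignore it.

\medskip\noindent\textbf{Step 2: the kernel.} Write $m=\sum_jm_j$, using a smooth partition of unity in $s$ at the points $s_j=j\lambda^{-1/2}$. For an interval $J$ put $m_J=\sum_{s_j\in J}m_j$. Let $k_j,k_J$ be the kernels and $U_J$ the corresponding operator.

Put $\varphi_y(s)=y_3-sy_1-\psi(s,y_2)$. By \eqref{m}, $k_j(y)$ is $\lambda^{-1/2}$ times an integral in $(s,\xi_3)$ with phase $\xi_3\varphi_y(s)$ and Jacobian $\xi_3$. Its amplitude is smooth at scale $\lambda^{-1/2}$ in $s$, because $b\gtrsim\lambda^{-1/3}$. Integration by parts gives
\begin{equation}\label{ker}
|k_j(y)|\lesssim\lambda\bigl(1+\lambda|\varphi_y(s_j)|+\lambda^{1/2}|\varphi_y'(s_j)|\bigr)^{-N}\mathbf 1_{\{|y_2-r(s_j)|\lesssim b\}} .
\end{equation}
Since $|\varphi_y''|\sim1$, for $|J|\gtrsim\lambda^{-1/2}$ we get
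\begin{equation}\label{triv}
\|k_J\|_1\lesssim b|J|,\qquad \|k_J\|_\infty\lesssim\lambda,\qquad \|m_J\|_\infty\lesssim A .
\end{equation}

\medskip\noindent\textbf{Step 3: the decomposition of \cite{BG}.} Let $l\in\{2,3\}$, and let $F_J$ denote $U_Jf$ or $m_J(D)f$. Divide an interval $J$ into $L$ equal subintervals, where $L=L(\eps)$ is large. Call subintervals \emph{separated} if their mutual distances are at least twice their length. At a given point, choose $J_1$ with $|F_{J_1}|$ largest, then $J_2$ largest among those separated from $J_1$, and so on. This gives
\[
|F_J|\le C|F_{J_1}|+L\prod_{i\le l}|F_{J_i}|^{1/l},
\]
with $C$ absolute. Iterating down to a length $\theta_*\gtrsim\lambda^{-1/2}$, we obtain
\begin{equation}\label{bg}
\|F\|_q^q\lessapprox\sum_{|J|\sim\theta_*}\|F_J\|_q^q+\sum_{\theta\ge\theta_*}\ \sum_{J_1,\dots,J_l}\Bigl\|\prod_{i\le l}|F_{J_i}|^{1/l}\Bigr\|_q^q .
\end{equation}
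Here $F=\sum_JF_J$, and $\theta$ takes $O(\log\lambda)$ values. The last sum runs over separated intervals of length $\theta$ with a common parent. It is absent if $\theta_*\ge|I|$.

In $F_J$ we may replace $f$ by its smooth Fourier projection $f_J$ to $\{s\in CJ,\ \xi_3\sim\lambda\}$. Interpolation between $p=1,2,\infty$ gives
\begin{equation}\label{orth}
\Bigl(\sum_{|J|=\theta}\|f_J\|_p^q\Bigr)^{1/q}\lesssim\|f\|_p\qquad\text{if } q\ge\max\{p,p'\}.
\end{equation}

\medskip\noindent\textbf{Step 4: the main estimates.} The next two propositions are proved in Subsections \ref{ssL4} and \ref{ssL3}.

\begin{proposition}\label{L4}
Put $\mathcal J(\theta)=\lambda^2w\,\theta^{-1}\min\{1,\theta_1/\theta\}^3$.

(a) If $|J|\le\delta^{1/2}$, then $\|U_Jf\|_4\lessapprox A\,\mathcal J(\delta^{1/2})^{1/4}\|f\|_2$.

(b) If $J,J'$ are separated intervals of length $\theta\ge\lambda^{2\eps}\delta^{1/2}$, then
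\[
\|U_Jf\cdot U_{J'}f'\|_2\lessapprox A^2\mathcal J(\theta)^{1/2}\|f\|_2\|f'\|_2 .
\]
\end{proposition}

\begin{proposition}\label{L3}
$\|m(D)\|_{3\to3}\lessapprox A\,(\Lambda\theta_0\delta^{-1/2})^{1/3}$.
\end{proposition}

Let $(X,Y)$ lie in the triangle with vertices $(\frac12,\frac14)$, $(1,0)$ and $(0,0)$. Its barycentric coordinates are $4Y$, $X-2Y$ and $1-X-2Y$. Interpolate Proposition \ref{L4} with the first two bounds in \eqref{triv}. The terms of \eqref{bg} with $l=2$ at scale $\theta$ then have constant
\[
(A^4\mathcal J(\theta))^Y\lambda^{X-2Y}(b\theta)^{1-X-2Y}=\Lambda^{X-4Y}\K_2(\theta).
\]
We take $\theta_*\sim\lambda^{2\eps}\delta^{1/2}$, and cut each interval of that length into $O(\lambda^{2\eps})$ intervals of length $\delta^{1/2}$. By \eqref{orth}, in this triangle
\begin{equation}\label{tri}
\Lambda^Y\|U\|\lessapprox\Lambda^{X-3Y}\max\{K,\K_2(\theta_1),\K_2(1)\}.
\end{equation}

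\medskip\noindent\textbf{Step 5: interpolation.} The quantity $\mathcal N=\Lambda^Y\|U\|$ is log-convex in $(X,Y)$. Let $V_1=(\frac12,\frac12)$ and $V_2=(\frac25,\frac15)$. We have the following bounds.
\begin{itemize}
\item By \eqref{triv}, $\mathcal N\lesssim b$ at $O_1$, $\mathcal N\lesssim K\Lambda^{-1/2}$ at $V_1$, and $\mathcal N\lesssim K\Lambda$ at $(1,0)$. Hence $\mathcal N\lesssim K$ at $O_3$.
\item By \eqref{tri}, $\mathcal N\lessapprox K$ at $V_2$ and at $O_4$, since $X+3Y\ge1$ at these points.
\item By Proposition \ref{L3} and duality, $\mathcal N\lessapprox\K_1(\theta_0)$ at $O_2$.
\end{itemize}
Now $\K_0=b$ at $O_1$, $\K_0=K$ at $V_1$ and $V_2$, and $\K_1(\theta_0)=K$ on the line $X+Y=1$. Therefore $\mathcal N\lessapprox\K_0$ on the triangle $O_1V_1V_2$, $\mathcal N\lessapprox K$ on the quadrilateral $V_1V_2O_4O_3$, and $\mathcal N\lessapprox\K_1(\theta_0)$ on the triangle $V_1O_2O_3$. The rest of $\overline{\Delta_0}$ is covered by \eqref{tri}. So $\mathcal N\lessapprox\K_0+\K$ on $\overline{\Delta_0}$.

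A point of $\Delta_0$ is a convex combination of $V_1$, with an arbitrarily small weight $\vartheta$, and a nearby point of $\overline{\Delta_0}$. This interpolation gains $\Lambda^{-\vartheta/2}$ and loses at most $\delta^{-C\vartheta}$. Since $\lambda=\Lambda/\delta$, we may take the $\eps$ in $\lessapprox$ much smaller than $\vartheta$. We conclude that, on $\Delta_0$,
\begin{equation}\label{st}
\Lambda^Y\|U\|\lesssim\Lambda^{-\eps'}\delta^{-\eps}(\K_0+\K).
\end{equation}

\medskip\noindent\textbf{Step 6: the supremum.} Apply \eqref{sob} to $F(y,t)=Uf(y-tv,t)$. Differentiating the phase in $t$ brings down $\xi_2(u+v_2)+\xi_3(\psi+v_3)$. After an integration by parts in $u$, this factor becomes
\[
\xi_3\bigl(\psi+v_3-(u+v_2)\psi_u\bigr)=\xi_3\bigl(\tau+v_3+O(w(1+|v_2|))\bigr),
\]
plus terms of size $(1+|v_2|)/b$. So $\partial_tF$ is $\Lambda R$ times a finite sum of functions of the same form as $F$. The translation by $tv$ preserves $L^q(\R^4)$ norms, and the theorem follows from \eqref{st}. \hfill$\Box$

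\subsection{Proof of Proposition \ref{L4}}\label{ssL4}

Expand $\chi(t)\tilde a(s,\zeta,t\xi_3/\lambda)$ in a Fourier integral in $t$. It then suffices to estimate $A\,Ef$, where
\[
Ef(y,t)=\int e^{i(y\cdot\xi-t\xi_3\Theta)}\hat f(\xi)\,d\xi
\]
and $\hat f$ is supported where $\xi_3\sim\lambda$, $|\zeta|\lesssim\lambda^\eps$ and $s\in J+O(\lambda^{-1/2})$. We use the coordinates
\[
\xi=\xi_3(-s,-\gamma(s)-w\zeta,1),\qquad d\xi=\xi_3^2w\,d\xi_3\,ds\,d\zeta .
\]

\medskip\noindent\textbf{(a)} The frequency support has measure $\lessapprox\lambda^3w\delta^{1/2}\sim\Lambda\mathcal J(\delta^{1/2})$. Bernstein's inequality therefore handles the case $\Lambda\sim1$ and the region where $\tilde a=O(\Lambda^{-N})$.

In the remaining region, $\Theta=\phi(x)-sx_1-\sigma x_2$ with $\nabla\phi(x)=(s,\sigma)$. Its Hessian determinant in $(s,\sigma)$ is $1/H\phi$, which has modulus $\sim b^2/\delta$. Fix $s_J\in J$ and substitute
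\[
s=s_J+\delta^{1/2}\tilde s,\qquad \sigma=\gamma(s_J)+\gamma'(s_J)(s-s_J)+w\tilde\sigma .
\]
By \eqref{asym} and $\delta^{1/2}\lesssim b$, $\Theta$ is an affine function plus $\delta\tilde\Theta(\tilde s,\tilde\sigma)$, where $\tilde\Theta$ is bounded in $C^\infty$. Also $|\det D^2\tilde\Theta|\sim\delta^{-2}\cdot\delta w^2\cdot b^2/\delta=1$.

The map $\xi\mapsto\tilde\xi=\delta\xi_3(-\tilde s,-\tilde\sigma,1)$ is linear, with $d\xi=\delta^{-5/2}w\,d\tilde\xi$ and $|\tilde\xi|\sim\Lambda$. The phase $\tilde\xi_3\tilde\Theta$ is homogeneous of degree one and has Hessian of rank two. For such phases the Strichartz estimate \cite{KT} bounds the $L^2(\R^3)\to L^4(\R^4)$ norm at frequency $\Lambda$ by $C\Lambda^{1/2}$. Hence
\[
\|Ef\|_4\lesssim(\delta^{-5/2}w)^{1/4}\Lambda^{1/2}\|f\|_2\sim\mathcal J(\delta^{1/2})^{1/4}\|f\|_2 .
\]

\medskip\noindent\textbf{(b)} Primes refer to the second factor. Let $\Delta\gtrsim\theta$ be the distance between $J$ and $J'$, and note that $\lambda^\eps w\ll\Delta$. We freeze two of the six variables in the map
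\begin{equation}\label{sum}
(\xi,\xi')\mapsto(\xi+\xi',\ \xi_3\Theta+\xi_3'\Theta'),
\end{equation}
and show that the resulting map is injective with a large Jacobian.

\emph{First bound.} Freeze $(\xi_3,\zeta)$. Consider two points $(s_i,\xi'_i)$, $i=1,2$, with the same value of $\xi+\xi'$. They have the same $\xi_3'$, and
\[
\xi_3'(s_1'-s_2')=-\xi_3(s_1-s_2),\qquad w(\zeta_1'-\zeta_2')=(s_1'-s_2')\bigl(\gamma[s_1,s_2]-\gamma[s_1',s_2']\bigr).
\]
By \eqref{asym}, $\partial_s\Theta=\tau'+O(\lambda^\eps w)$ and $w^{-1}\partial_\zeta\Theta=-r+O(b)$. By the mean value theorem, the last components of \eqref{sum} differ by
\[
\xi_3(s_1-s_2)\Bigl((\tau+u\gamma)[s_1,s_2]-(\tau+u\gamma)[s_1',s_2']+O(\lambda^\eps w)\Bigr)
\]
for some $u$ within $O(b)$ of $r(2I)$. By (S2) this has modulus $\gtrsim\lambda\Delta|s_1-s_2|$.

So the map is injective in $(s,\xi')$, with Jacobian $\gtrsim\lambda\theta$. Apply Plancherel's theorem, and then the Cauchy--Schwarz inequality in $(\xi_3,\zeta)$, which ranges over a set of measure $\lessapprox\lambda$. This gives
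\[
\|Ef\,Ef'\|_2^2\lessapprox\lambda\cdot(\lambda\theta)^{-1}\cdot\lambda^2w\,\|f\|_2^2\|f'\|_2^2=\lambda^2w\theta^{-1}\|f\|_2^2\|f'\|_2^2 .
\]
This proves (b) when $\theta\le\lambda^\eps\theta_1$.

\emph{Second bound.} Let $\theta>\lambda^\eps\theta_1$, so that $\beta\Delta^3\gg\lambda^\eps w$. Freeze $(\zeta,\zeta')$. The map \eqref{sum} becomes $\xi_3G_\zeta(s)+\xi_3'G_{\zeta'}(s')$, where
\[
G_\zeta=(-s,-\gamma-w\zeta,1,\Theta)=G+O(\lambda^\eps w)\ \text{ in }C^1,\qquad G=(-s,-\gamma,1,\tau).
\]
Let $s_1,s_2$ lie near $J$, and $s_1',s_2'$ near $J'$. Put $\gamma_*=\gamma-g(s_1)\tilde\tau$. The determinant of $G(s_1)$, $G[s_1,s_2]$, $G(s_1')$, $G[s_1',s_2']$ equals
\[
\pm\prod_{i,j}(s_i'-s_j)\,\Bigl(\gamma_*[s_1,s_2,s_1']\,\tilde\tau[s_1,s_2,s_1',s_2']-\tilde\tau[s_1,s_2,s_1']\,\gamma_*[s_1,s_2,s_1',s_2']\Bigr).
\]
Since $\gamma_*''=(g-g(s_1))\tilde\tau''$ and $I$ is short, we have $|\gamma_*''|\ll\beta$ and $|\gamma_*'''|\sim\beta$. So the determinant has modulus $\sim\beta\Delta^4$.

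After column operations the third column is $O(\Delta^2)$ and the fourth is $O(\Delta)$. Hence replacing $G$ by $G_\zeta$ and $G_{\zeta'}$ changes the determinant by $O(\lambda^\eps w\Delta)\ll\beta\Delta^4$.

The difference of two values of our map is a linear combination of these four columns. So the map is injective in $(\xi_3,s,\xi_3',s')$. Taking $s_1=s_2$ and $s_1'=s_2'$ shows that its Jacobian is $\gtrsim\lambda^2\beta\theta^4$. Plancherel's theorem and the Cauchy--Schwarz inequality in $(\zeta,\zeta')$ give the constant $(\lambda^2w)^2/(\lambda^2\beta\theta^4)=\mathcal J(\theta)$. \hfill$\Box$

\subsection{Proof of Proposition \ref{L3}}\label{ssL3}

Let $J\subset I$ have length $\theta\gtrsim\delta^{1/2}$ and center $s_J$. Let $S_J$ be the part of the strip with $s\in J$. Let $S_J^*$ be the set of points $P(s,u)$ with $s\in2J$ and $z\in2V$. Both have area $\sim b\theta$. Define
\[
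\ell_1(y)=y_1+\gamma'(s_J)y_2,\qquad \ell_3(y)=y_3-s_Jy_1-\gamma(s_J)y_2 .
\]

\begin{lemma}\label{flat}
Let $y\in S_J$, $|h_1|\ll\min\{\theta,b\}$ and $|h_2|\ll b$. Then there is $y'\in S_J^*$ with $\ell_1(y'-y)=h_1$, $y_2'-y_2=h_2$ and
\[
|\ell_3(y'-y)|\lesssim\theta|h_1|+(\alpha\theta^2+w)|h_2| .
\]
The same holds if $V$ is replaced by $\frac32V$ in the definition of $S_J$.
\end{lemma}

\begin{proof}
On $S_J^*$ we have $\psi_u=\gamma(s)+O(w)$ and $\psi_{su}=\gamma'(s)+O(w/b)$. Since $dy_3=s\,dy_1+\psi_u\,du$, it follows that
\[
-\psi_{ss}\,ds=d\ell_1+O(\alpha\theta+w/b)\,du,\qquad d\ell_3=(s-s_J)\,d\ell_1+O(\alpha\theta^2+w)\,du .
\]
Move along a segment in the coordinates $(\ell_1,u)$. Because $w\lesssim\delta^{1/2}\lesssim\min\{\theta,b\}$, the first formula shows that $s$ changes by $\ll\min\{\theta,b\}$. So we stay in $S_J^*$. Now integrate the second formula.
\end{proof}

Put $N_0=\Lambda\theta_0\delta^{-1/2}=b\theta_0/A$. We use \eqref{bg} and \eqref{orth} with $l=3$, $p=q=3$ and $\theta_*\sim\lambda^\eps\theta_0$. For $|J|\sim\theta_*$, \eqref{triv} gives
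\[
\|m_J(D)\|_{3\to3}\lessapprox A^{2/3}(b\theta_0)^{1/3}=AN_0^{1/3}.
\]
It remains to treat $F_i=m_{J_i}(D)f$, where $J_1,J_2,J_3$ are separated children of an interval $J$ of length $\theta\ge\theta_*$. In this case $\theta_0^2=w/\alpha$ and $N_0^2=\Lambda^2/(\alpha b)$.

We use the following theorem of Bennett--Carbery--Tao \cite[Theorem 1.16 and Lemma 2.2]{BCT}. Let $\Sigma_1,\Sigma_2,\Sigma_3\subset\R^3$ be compact surfaces with bounded $C^2$ norms. Suppose that any three unit normals, one from each surface, have determinant $\gtrsim1$ in modulus. If $\hat F_i$ is supported within $O(1/R_0)$ of $\Sigma_i$, then for every ball $B$ of radius $R_0$
\begin{equation}\label{bct}
\int_B|F_1F_2F_3|\le C_\eps R_0^{\eps-3/2}\prod_i\|F_i\|_2 .
\end{equation}

Substitute $s=s_J+\theta\tilde s$ and $\sigma=\gamma(s_J)+\gamma'(s_J)(s-s_J)+\alpha\theta^2\tilde\sigma$, and put $\tilde\xi=\lambda^{-1}\xi_3(-\tilde s,-\tilde\sigma,1)$. This is a linear change of $\xi$. In the new variables, $\hat F_i$ is supported within $O(1/R_0)$ of three separated sectors of a cone $\tilde\sigma=\tilde\gamma(\tilde s)$. Here $|\tilde\gamma''|\sim1$ and $R_0=\alpha\theta^2/(\lambda^\eps w)$. These sectors satisfy the transversality hypothesis. In the original variables, a ball of radius $R_0$ corresponds to the box
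\[
T=\{|\ell_1(y)|\le\alpha\theta\varrho,\ |y_2|\le\varrho,\ |\ell_3(y)|\le\alpha\theta^2\varrho\},\qquad \varrho=(\lambda^{1+\eps}w)^{-1}\ll b .
\]

Let $\omega_T(y)=|T|^{-1}(1+\|y\|_T)^{-N}$, where $\|\cdot\|_T$ is the norm with unit ball $T$. Put $\mathcal AF=(|F|^2*\omega_T)^{1/2}$. Localize \eqref{bct} to translates of $T$ by band-limited cut-offs, and sum. We get
\begin{equation}\label{env}
\int|F_1F_2F_3|\lessapprox\int\prod_i\mathcal AF_i\le\prod_i\|\mathcal AF_i\|_3 .
\end{equation}

Clearly $\|\mathcal AF_i\|_2\lesssim A\|f\|_2$. For an $L^\infty$ bound we locate the kernel. By \eqref{ker}, $k_{J_i}$ has $L^1$ norm $O(\lambda^{-N})$ off the set of $y$ for which $|\varphi_y(s_j)|\le\lambda^{\eps-1}$ and $|\varphi_y'(s_j)|\le\lambda^{\eps-1/2}$ for some $j$. For such $y$, $\varphi_y$ has a critical point within $O(\lambda^{\eps-1/2})$ of $s_j$, with critical value $O(\lambda^{2\eps-1})$. So the kernel is negligible off the vertical $O(\lambda^{2\eps-1})$-neighborhood $Z$ of a slight enlargement of $S_J$.

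By Lemma \ref{flat}, $Z+T$ lies within vertical distance $\lessapprox\alpha\theta^2\varrho$ of $S_J^*$. Hence
\[
\frac{|Z+T|}{|T|}\lessapprox\frac{b\theta\cdot\alpha\theta^2\varrho}{\alpha^2\theta^3\varrho^3}\lessapprox N_0^2 .
\]
Up to a negligible error, $F_i$ on $y+T$ depends only on the values of $f$ on $y+T-Z$. So Plancherel's theorem gives $\|F_i\|_{L^2(y+T)}\lessapprox AN_0|T|^{1/2}\|f\|_\infty$. That is, $\|\mathcal AF_i\|_\infty\lessapprox AN_0\|f\|_\infty$.

Interpolation gives $\|\mathcal AF_i\|_3\lessapprox AN_0^{1/3}\|f\|_3$. Insert this into \eqref{env}, with $f_{J_i}$ in place of $f$. The proposition follows from \eqref{bg} and \eqref{orth}. \hfill$\Box$

\section{Proof of Theorem \ref{main}(1)}\label{s3}

Suppose first that $\phi$ varies in a bounded subset of $C^\infty$ and $|H\phi|\sim1$. After a localization and a linear change of $x$, we have $|\partial_{11}\phi|\sim1$. Then \eqref{m} is a strip multiplier with $b=\delta=1$, $r=\gamma=0$, $\tau=s^2$ and $\Psi=\psi-\tau$. By Theorem \ref{model}, the graph translated by $v=(0,0,v_3)$ satisfies the known bound
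\begin{equation}\label{nd}
\|\M_\mu\|\lesssim(1+|v|)^Y,\qquad (X,Y)\in\Delta_0 .
\end{equation}

We next decompose a neighborhood of an orbit of Type B. We allow perturbations, which are needed in Section \ref{s5}. Thus either $\phi=\Phi$, or $\phi$ is analytic at the origin and $\phi_\rho:=\rho^{-1}\phi\circ D_\rho$ tends to a polynomial $\Phi$ as $\rho\to0$. In both cases $H\Phi\not\equiv0$.

\begin{lemma}\label{dec}
Let $x^0$ lie on an orbit $\Gamma$ of Type B of $\Phi$. Let $\mu$ be a smooth measure on the graph of $\phi_\rho$ over a small neighborhood of $x^0$. Assume that $\rho$ is small unless $\phi=\Phi$. Then each multiplier \eqref{m} is a sum of strip multipliers with the following properties.

(i) The width $b$ is small and dyadic, and $b^n\lesssim\delta\lesssim b^3$. If $\phi=\Phi$, then $\delta=b^n$.

(ii) For each $b$ and each dyadic size of $\Lambda$ there are $O(1)$ terms, counting all $\lambda$ together.

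(iii) The curve $u=r(s)$ is the rescaled real part of a Puiseux root of $H\phi$; it is $\Gamma$ if $\phi=\Phi$. Along it, $(s,\gamma)=\nabla\phi_\rho$ and $\tau=\phi_\rho-x\cdot\nabla\phi_\rho$. For small $\rho$, the function $\tau+c/\rho$ has a size.
\end{lemma}

\begin{proof}
Let $\dot x$ be the velocity of $\rho\mapsto D_\rho x^0$ at $\rho=1$. Then
\[
D^2\Phi(x^0)\,\dot x=\bigl((1-\kappa_1)\partial_1\Phi,\ (1-\kappa_2)\partial_2\Phi\bigr)\ne0 .
\]
So $D^2\Phi(x^0)=\pm e\otimes e$ with $e\cdot\dot x\ne0$. Interchanging the two variables in the definition of $(s,u)$ if necessary, we have $\partial_{11}\Phi(x^0)\ne0$. Then $s$ is a parameter along $\Gamma$.

Assume that $x_1^0>0$; the other cases are symmetric. Rescale the Puiseux factorization of $H\phi$. Near $x^0$ this gives
\[
H\phi_\rho(x)=\text{(unit)}\cdot\prod_{i=1}^{n-2}\bigl(x_2-k_i(x_1)\bigr).
\]
The $k_i$ are rescaled complex Puiseux series whose graphs tend to $\Gamma$. If $\phi=\Phi$, all these graphs equal $\Gamma$. For small $\rho$, a rescaled Puiseux series has a size near $x_1^0$, given by its leading term. This applies to $k_i-k_l$ and to $\operatorname{Im}k_i$.

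Put $d_{il}=|k_i(x_1^0)-k_l(x_1^0)|$ and $\delta_i(b)=b^2\prod_l(b+d_{il})$. Define $b_i$ by $\delta_i(b_i)=1/\lambda$, and put
\[
\omega_i(x)=\bigl(|x_2-k_i(x_1)|^2+b_i^2\bigr)^{1/2}.
\]
Insert into the amplitude of \eqref{m} a dyadic partition of unity in each $\omega_i$. Consider one resulting term, on which $\omega_l\sim\beta_l$ for each $l$. Let $b=\beta_i$ be the least of the $\beta_l$, and put $\delta=\delta_i(b)$. Then $b\gtrsim b_i+|\operatorname{Im}k_i|$, so $\lambda\delta\gtrsim1$. Also $\beta_l\sim b+d_{il}+b_l$ for every $l$. This gives (i) and (ii).

Let $u=r(s)$ be the curve $x_2=\operatorname{Re}k_i(x_1)$. The term is supported where $|z|\lesssim1$. In the coordinates $(s,z)$, each function $(x_2-k_l)/(b+d_{il})$ is bounded in $C^\infty$. Hence so are the cut-offs and $b^2\delta^{-1}\psi_{uu}$.

Taylor's formula in $u$ at $r(s)$ now gives (S1), with $\gamma$ and $\tau$ as in (iii). Differentiation gives $\tau''+r\gamma''=\psi_{ss}-r'^2\psi_{uu}$ on the curve. As $\psi_{uu}$ is small near $x^0$, this gives (S2).

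Up to nonvanishing factors, the two functions in (S3) are the Wronskians of $(1,s,\gamma)$ and $(1,s,\gamma,\tau)$ with respect to $x_1$. These Wronskians are rescaled Puiseux series, or powers of $x_1$ if $\phi=\Phi$. So they have sizes. For small $\rho$, so does $\tau+c/\rho$.

Finally, suppose that $\lambda\delta\gg1$. We claim that $|x_2-k_l|\sim b+d_{il}$ on the support, for every $l$. This is clear if $d_{il}\gg b$. Otherwise $\delta_l(b)\sim\delta\gg1/\lambda$, so $b_l\ll b$, and the claim follows from $\omega_l\gtrsim b$. Thus $|\Psi_{zz}|\sim1$ on the support. A partition into $O(1)$ small rectangles in $(s,z)$ completes the proof.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{main}(1).} Decompose $\eta$ dyadically with respect to $D_\rho$. By \eqref{lin}, the piece at scale $\rho$ has norm $\rho^{1/d-(1+1/d)(X-Y)}$ times the norm of a piece of the graph of $\Phi$ over a fixed annulus, translated by $v=(0,0,c/\rho)$. By \eqref{O}, it suffices to bound the latter norm by $C(1+|v|)^Y$. Away from the zeros of $H\Phi$ this is \eqref{nd}. We treat a small neighborhood of a point of each orbit.

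\medskip\noindent$\bullet$ \textbf{Type A1.} Decompose dyadically into pieces $|x_2|\sim\nu$, and rescale $x_2$ by $\nu$ and $x_3$ by $\nu^n$. The new graphing function is a small perturbation of $ax_1^\iota x_2^n$. The Hessian determinant of this monomial is $a^2\iota n(1-\iota-n)x_1^{2\iota-2}x_2^{2n-2}$, which is nonzero by \eqref{ass}. By \eqref{nd}, the piece has norm
\[
\lesssim\nu^{1-(n+1)(X-Y)}(1+|v|\nu^{-n})^Y .
\]
This is summable in $\nu$ under \eqref{A1}.

\medskip\noindent$\bullet$ \textbf{Type A2.} Here $\Gamma$ is a curve $x_2=k(x_1)=a|x_1|^{\kappa_2/\kappa_1}$ with $k''\ne0$, and $\Phi=(x_2-k(x_1))^nQ(x)$ with $Q\ne0$. On the piece $|x_2-k(x_1)|\sim\nu$, use $x_1$ and $u=\nu^{-n}\Phi(x)$ as coordinates. The linear map $y\mapsto(y_1,\nu^{-n}y_3,y_2)$ carries this piece to the graph of
\[
k(x_1)+\nu Z_\nu(x_1,u),\qquad |u|\sim1,
\]
translated by $v_2=c/(\rho\nu^n)$ in the $u$-direction. The function $Z_\nu$ is smooth up to $\nu=0$, and $Z_0=\pm|u/Q|^{1/n}$. So $|\partial_u^2Z_\nu|\sim1$.

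The partial Legendre transform is therefore $\tau(s)+\nu\Psi(s,u)$, where $|\tau''|\sim|\Psi_{uu}|\sim1$ and $\tau=k-x_1k'\ne0$. Hence \eqref{m} is a strip multiplier with
\[
b=1,\qquad r=\gamma=0,\qquad \theta_0=\theta_1=1,\qquad \delta=\max\{\nu,1/\lambda\}.
\]
The change of variables contributes the factor $\nu^{1-n(X-Y)}$.

If $c=0$, then $R\sim1/\delta$ and
\begin{equation}\label{cyl}
R^Y(\K_0+\K)\sim1+\delta^{(1-3X+Y)/2}+\delta^{1-2X}+\delta^{2Y-X}.
\end{equation}
Since $\nu\le\delta\le1$, Theorem \ref{model} and \eqref{A2} let us sum in $\lambda$ and $\nu$.

If $c\ne0$, then $R\lesssim(1+|v|)\nu^{-n}$. Also $nX<1$ gives $X<\frac12$. Together with $X<3Y$, this gives $\K_0+\K\lesssim1$. The sum in $\lambda$ is then $\lesssim\nu^{1-nX-\eps}(1+|v|)^Y$, which is summable in $\nu$.

\medskip\noindent$\bullet$ \textbf{Type B.} Apply Lemma \ref{dec}, with $\delta=b^n$. Parametrize $\Gamma$ by $t\mapsto D_tx^0$. Along it, $\partial_1\Phi$, $\partial_2\Phi$ and $\tau$ are constant multiples of $t^{1-\kappa_1}$, $t^{1-\kappa_2}$ and $t$. Distinct powers of $t$ have nonvanishing Wronskians. So
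\[
\text{B1: }\ \theta_0=\theta_1=1;\qquad \text{B2: }\ \theta_0\sim b^{\frac{n-1}2},\ \theta_1=1;\qquad \text{B3: }\ \theta_0\sim b^{\frac{n-1}2},\ \theta_1\sim b^{\frac{n-1}3}.
\]
We always have $R\lesssim(1+|v|)/\delta$, and
\begin{equation}\label{list}
\begin{aligned}
\delta^{-Y}K&=b^{1-X+Y}\delta^{(1-3X+Y)/2},\\
\delta^{-Y}\K_1(\theta_0)&=b^{1-X+Y}\delta^{1-2X}\theta_0^{X+Y-1},\\
\delta^{-Y}\K_2(\theta_1)&=b^{1-X+Y}\delta^{2Y-X}\theta_1^{1-X-3Y}.
\end{aligned}
\end{equation}
The first quantity is a positive power of $b$ exactly when \eqref{b1} holds. For the second, the condition is \eqref{b2} in Type B1 and \eqref{b3} otherwise. For the third, it is \eqref{b5} in Type B3 and \eqref{b4} otherwise. The remaining terms are $\delta^{-Y}\K_0=b^{1-X+Y}$ and, in Type B3, $\delta^{-Y}\K_2(1)\sim b^{1-X}\delta^{3Y-X}$. Both are positive powers of $b$ on $\Delta_0$.

In Type B2 with $c=0$ we have $\tau=0$, and we use Remark \ref{vertex} instead. There $R^YK\sim b^{1-X}\delta^{(1-3X+3Y)/2}$, which is a positive power of $b$ exactly when \eqref{b6} holds.

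In all cases Theorem \ref{model} lets us sum in $\Lambda$ and $b$. \hfill$\Box$

\section{Proof of Theorem \ref{main}(2)}\label{s4}

For a positive measure $\mu$, let $\T(\mu)$ be the best constant in \eqref{tests}. It is at most $\|\M_\mu\|$, it is monotone in $\mu$, and it obeys \eqref{lin}. By John's theorem we may use symmetric convex bodies in place of ellipsoids.

If $T$ is such a body, then $\M_\mu\mathbf 1_{3T}\ge\mu(y^0+T)$ on $\bigcup_{1\le t\le2}(ty^0+T)$. Hence
\begin{equation}\label{box}
\T(\mu)\gtrsim\mu(y^0+T)\,|T|^{Y-X}(1+\|y^0\|_T)^Y .
\end{equation}

\begin{proposition}\label{lower}
Consider a strip with small $\delta$ which is an affine image of a piece of a fixed compact analytic surface. Let $\mu$ be the measure $dx$ on $S_I^*$, translated by $v=(0,0,v_3)$. Suppose that $\tau+v_3$ has size $\mathfrak t$, and let $C$ be a large constant.

(a) If $\mathfrak t\ge Cw$, then $R^Y\K\lesssim\T(\mu)$.

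(b) If $\mathfrak t\le Cw$ and $b$ is small, then $R^YK\lesssim\T(\mu)$.
\end{proposition}

\begin{proof}
Let $\theta\in\{\delta^{1/2},\theta_0\}$ and take $J\subset I$ with $|J|\sim\theta$. Put
\[
T=\{|\ell_1(y)|\le\delta/\theta,\ |y_2|\le b,\ |\ell_3(y)|\le\delta\}.
\]
Since $\alpha\theta^2\lesssim w$, Lemma \ref{flat} gives $\mu(y+CT)\gtrsim b\delta/\theta$ for all $y\in S_J+v$.

In case (b) we have $R\sim1/b$ and $|r|\sim1$, by Remark \ref{vertex}. So $\|y\|_T\gtrsim1/b$, and (b) follows from \eqref{box} with $\theta=\delta^{1/2}$.

In case (a) we have $R\sim\mathfrak t/\delta$.

\medskip\noindent$\bullet$ \textbf{The first test.} We have $\M_\mu\mathbf 1_{2CT}\gtrsim b\delta/\theta$ on $\bigcup_{1\le t\le2}t(S_J+v)$. The map $(t,x)\mapsto t(P+v)$ has Jacobian
\[
t^2|\psi-u\psi_u+v_3|=t^2|\tau+v_3+O(w)|\sim\mathfrak t .
\]
Its multiplicity is bounded, because a line meets a compact analytic surface in a bounded number of isolated points. So the union has measure $\gtrsim\mathfrak t\,b\theta$. Therefore
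\[
\T(\mu)\gtrsim(b\delta/\theta)\,(\mathfrak t\,b\theta)^Y(b\delta^2/\theta)^{-X}\sim R^Y\K_1(\theta).
\]
This accounts for $K$ and $\K_1(\theta_0)$.

\medskip\noindent$\bullet$ \textbf{The second test.} Now let $\theta\in\{\theta_1,1\}$ and $|J|\sim\theta$. For $(y,t')\in\R^4$ put
\[
\mathcal L_s(y,t')=y_3-sy_1-\gamma(s)y_2-t'(\tau(s)+v_3).
\]
With a small constant $c_0$, let $\tilde E\subset\R^4$ be the box
\[
|\partial_s^j\mathcal L_{s_J}(y,t')|\le c_0\delta\theta^{-j}\quad(j=0,1,2),\qquad |y_2-u_0t'|\le c_0b\min\{1,\theta_1/\theta\}^3 .
\]
We have $\partial_s^2\mathcal L_s=-\tilde\tau''(s)\bigl(t'+g(s)(y_2-u_0t')\bigr)$. So the four linear forms defining $\tilde E$ have determinant of modulus $\sim1$, and
\[
|\tilde E|\sim b\delta^3\theta^{-3}\min\{1,\theta_1/\theta\}^3 .
\]
Since $|g'|\sim\beta$ and $\beta\theta_1^3\le w$, the bounds $|\partial_s^j\mathcal L_s|\lesssim\delta\theta^{-j}$, $j\le2$, hold on $\tilde E$ for all $s\in J$. Also $|t'|+|y_2|\lesssim c_0b$ on $\tilde E$.

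For fixed $y$, the $t'$-section of $\tilde E$ has length $\lesssim\delta/\mathfrak t$. So the projection of $\tilde E$ to $\R^3$ has measure $\gtrsim R|\tilde E|$. Project the John ellipsoid of $\tilde E$. We obtain an ellipsoid $E$ with $|E|\gtrsim R|\tilde E|$, and a linear function $t'(y)$ with $(y,t'(y))\in\tilde E$ for $y\in E$. Put $t(y)=\frac32+t'(y)$.

Let $y\in E$ and $P=P(s,u)\in S_J$. Then $y-t(y)(P+v)=-\frac32y'$, where
\[
(y',1)=(P+v,1)-\tfrac23\bigl[(y,t')-t'(P+v,1)\bigr].
\]
By (S1), $\mathcal L_s(P+v,1)=O(\delta)$ and $\partial_s\mathcal L_s(P+v,1)=O(w)$. By linearity, $\mathcal L_s(y',1)=O(\delta)$, $\partial_s\mathcal L_s(y',1)=O(\delta^{1/2})$, and $|y_2'-u|\lesssim c_0b$.

By (S1) again, the function $\varphi_{y'-v}$ of Step 2 is $O(\delta)$ at $s$, and its derivative there is $O(\delta^{1/2})$. It therefore has a critical point within $O(\delta^{1/2})$ of $s$, with critical value $O(\delta)$. This means that $y'$ lies in the vertical $O(\delta)$-neighborhood $F$ of $S_J^*+v$.

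Take $f=\mathbf 1_{-\frac32F}$. Then $\|f\|_p\lesssim(b\theta\delta)^X$, and $A_{t(y)}f(y)\gtrsim b\theta$ on $E$. Hence
\[
\T(\mu)\gtrsim(b\theta)^{1-X}\delta^{-X}|E|^Y\gtrsim R^Y\K_2(\theta).\qedhere
\]
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{main}(2).} Suppose that \eqref{tests} holds. We show that all the inequalities defining $\mathcal P$ hold with $\le$ in place of $<$.

Large balls give $Y\le X$. If $\phi+c-x\cdot\nabla\phi$ vanished on an open set, then $D^2\phi\,x=0$ and $H\phi=0$ there. So near the origin there is a patch whose tangent planes avoid the origin. On it we use three standard examples.
\begin{itemize}
\item The first test with a ball of radius $\delta$ gives $\delta^2\lesssim\delta^{3X}$.
\item The second test with such a ball, and with $f$ the indicator function of a $\delta$-neighborhood of the reflected patch, gives $\delta^{3Y}\lesssim\delta^X$.
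\item Inequality \eqref{box} with a $\delta^{1/2}\times\delta^{1/2}\times\delta$ box gives $2X-Y\le1$.
\end{itemize}
So $(X,Y)\in\overline{\Delta_0}$. This argument applies to any $\phi$ with $H\phi\not\equiv0$.

Next apply \eqref{box}, with $T$ a fixed cube, to the rescaled pieces of Section \ref{s3}. Letting $\rho\to0$ gives \eqref{O}. Now fix a small $\rho$ and let $\nu\to0$. This gives \eqref{A1} in Type A1. In Type A2 it gives $nX\le1$ if $c\ne0$, and $n(X-Y)\le1$ if $c=0$.

For Type A2 with $c=0$ we have $\mathfrak t\sim1$. Proposition \ref{lower}(a) with $\delta=\nu$, together with \eqref{cyl}, gives the rest of \eqref{A2}.

For Type B we fix a small $\rho$ and let $b\to0$, with $\delta=b^n$. In Type B2 with $c=0$, Proposition \ref{lower}(b) gives \eqref{b6}. In all other cases $\tau+c/\rho\ne0$. For Type B1 with $c=0$, this holds because $\gamma''=0$ forces $\tau''\ne0$, and $\tau$ is a multiple of the orbit parameter. Then Proposition \ref{lower}(a) shows that the three quantities in \eqref{list} stay bounded. \hfill$\Box$

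\section{Proofs of Theorem \ref{analytic} and Theorem \ref{global}}\label{s5}

\subsection{Proof of Theorem \ref{analytic}}

A compact edge of the Newton polygon determines weights $\kappa$ and an edge polynomial $\Phi$, with $\phi_\rho\to\Phi$. We have $\kappa_i<1$ because $\nabla\phi(0)=0$. A mixed homogeneous polynomial with such weights and $H\Phi\equiv0$ is a multiple of a power of a linear form \cite[Theorem 1.1]{LW2}. Nondegeneracy excludes this, so $H\Phi\not\equiv0$.

We use the standard covering of a small neighborhood of the origin by the regions attached to the edges and vertices of the polygon. Up to a null set, it consists of pieces of two kinds.
\begin{itemize}
\item \emph{Edge pieces} $D_\rho\Omega$, where $\rho$ is small and dyadic, and $\Omega$ is a compact set on which $\nabla\Phi\ne0$. If an endpoint of the edge lies on a coordinate axis, we include the region of that vertex in the edge pieces. This is allowed, since $\nabla\Phi\ne0$ on the corresponding axis away from the origin.
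\item \emph{Vertex pieces.} These are dyadic rectangles on which $\phi$, after rescaling, is a small perturbation of a monomial $ax_1^ix_2^j$ with $ij\ne0$.
\end{itemize}
The monomials have nonzero Hessian determinant off the axes; in particular $H\phi\not\equiv0$. The zeros of $H\Phi$ in $\Omega$ lie on orbits of Type B, to which Lemma \ref{dec} applies. By positivity we may treat the pieces separately, with smooth cut-offs. We choose the neighborhood so small that the cut-off in the hypothesis is $\gtrsim1$ on all of them.

By Section \ref{s4}, $(X,Y)\in\overline{\Delta_0}$. Since $X<3Y$, we have $\vartheta(X,Y)\in\Delta_0$.

Consider a piece of area $\mathfrak a$. Let $L$ be the linear map of $\R^3$ that produces it from its rescaled version, and let $v$ be the rescaled translation. Put
\[
Q(X,Y)=\mathfrak a\,|\det L|^{Y-X}(1+|v|)^Y .
\]
By \eqref{box} and the hypothesis, $Q(X,Y)\lesssim1$. Also $Q(0,0)=\mathfrak a$, and $\log Q$ is affine in $(X,Y)$. So $Q(\vartheta X,\vartheta Y)\lesssim\mathfrak a^{1-\vartheta}$. By \eqref{nd}, this bounds the contribution of a vertex piece. It also bounds the nondegenerate part and the Schwartz part of an edge piece.

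For a strip in an edge piece, consider the five quantities
\begin{equation}\label{five}
\mathfrak a\,|\det L|^{Y-X}R^Y\times\bigl(\K_0,\ K,\ \K_1(\theta_0),\ \K_2(\theta_1),\ \K_2(1)\bigr).
\end{equation}
At $(X,Y)$ they are $O(1)$. For the first, this holds because $R^Y\K_0\lesssim(1+|v|)^Y$. For the others it follows from the hypothesis, Proposition \ref{lower} and Remark \ref{vertex}.

At $(0,0)$ the five quantities are $O(\mathfrak ab)$, and their logarithms are affine in $(X,Y)$. Hence they are $O((\mathfrak ab)^{1-\vartheta})$ at $\vartheta(X,Y)$. By Theorem \ref{model} and $\delta\gtrsim b^n$, the strip multiplier contributes
\[
\lesssim\Lambda^{-\eps'}b^{-n\eps}(\mathfrak ab)^{1-\vartheta}.
\]
For small $\eps$ this can be summed over $\Lambda$, $b$ and all pieces. \hfill$\Box$

\subsection{Proof of Theorem \ref{global}}

The function $\phi$ is nondegenerate, with the single edge polynomial $\Phi=c_1x_1^2+c_2x_2^n$. The zeros of $H\Phi$ form the $x_1$-axis. Let $X=Y=1/p_0$, so that $0<2X-1\le1/n_e$. We show directly that $Q$ and the quantities \eqref{five} are $O(1)$. The preceding proof then shows that $\M_{loc}$ is bounded on $L^p$ for $p>p_0$.

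Since $2n_e>n$,
\[
Q\sim\rho^{\frac12+\frac1n-X}\le\rho^{\frac1n-\frac1{2n_e}}\le1 .
\]
Since $X>\frac12$, we have $\K\sim\K_1(\theta_0)$. Also $R\sim(\rho\delta)^{-1}$. So it remains to bound $Q\,b\,(\theta_0/\delta)^{2X-1}$, and it suffices to prove
\begin{equation}\label{goal}
\theta_0/\delta\lesssim b^{-n_e}\rho^{\frac12-\frac{n_e}n}.
\end{equation}

Put $\tilde\phi(x_1,z)=\phi(x_1,\omega(x_1)+z)$. Then
\[
H\phi=(\tilde\phi_{11}-\omega''\tilde\phi_z)\tilde\phi_{zz}-\tilde\phi_{1z}^2 .
\]
For the weights in \eqref{exc}, $\tilde\phi_{1z}^2$ has degree at least $2-\frac2n-\frac{2(n-1)}{nk}>1-\frac2n$. Hence $H\phi=2c_1c_2n(n-1)z^{n-2}$ plus terms of higher degree. So every Puiseux root of $H\phi$, and its real part, satisfies $z=o(|x_1|^{k/(n-1)})$.

Along such a curve, \eqref{exc} gives $\partial_2\phi=c_3x_1^k+\cdots$ and $\partial_1\phi=2c_1x_1+\cdots$, as Puiseux series. After rescaling, Lemma \ref{dec}(iii) gives
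\[
\alpha\sim\rho^{\frac k2-1+\frac1n}.
\]
Since $k\ge2$, we have $\theta_0\le(\delta/(b\alpha))^{1/k}$. Using $\delta\gtrsim b^n$, we obtain
\[
\theta_0/\delta\lesssim b^{\frac{n-1}k-n}\alpha^{-1/k}\sim b^{-n_e}\rho^{\frac12-\frac{n_e}n}.
\]
This is \eqref{goal}. The appendix now gives the bound for $\M$. \hfill$\Box$

\section{Appendix: from the local to the global operator}

We use the bootstrapping argument of Nagel--Stein--Wainger \cite{NSW}. Let $\phi$ be as in Theorem \ref{global} and let $p_0<p<2$. Larger $p$ follow by interpolation with $L^\infty$. Put $\M_jf=\sup_{2^j\le t\le2^{j+1}}|A_tf|$, and let $P_l$ be the Littlewood--Paley projections. With $M_{HL}$ the Hardy--Littlewood maximal operator,
\[
\sup_j\M_jf\lesssim M_{HL}f+\sum_{l\ge1}\sup_j\M_jP_{l-j}f .
\]

Near the origin $\partial_u^n\psi\ne0$. So van der Corput's lemma in \eqref{m} gives $|\hat\mu|+|\nabla\hat\mu|\lesssim|\xi|^{-1/2-1/n}$. By \eqref{sob}, $\|\M_0P_l\|_{2\to2}\lesssim2^{-l/n}$. Interpolating with the local bound at an exponent between $p_0$ and $p$, we get $\|\M_0P_l\|_{p\to p}\lesssim2^{-\eps l}$ for some $\eps>0$.

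Restrict $j$ to a finite set, and let $B<\infty$ be the $L^p$ norm of $\sup_j\M_j$. By scaling, the map $(f_j)\mapsto(\M_jP_{l-j}f_j)$ has norm $O(2^{-\eps l})$ on $L^p(\ell^p)$. It has norm $O(B)$ on $L^p(\ell^\infty)$, by positivity and the bound $|P_{l-j}f_j|\lesssim M_{HL}(\sup_i|f_i|)$. So its norm on $L^p(\ell^2)$ is $O(2^{-\eps lp/2}B^{1-p/2})$.

The Littlewood--Paley inequality now gives $B\lesssim1+B^{1-p/2}$. Hence $B\lesssim1$, uniformly in the finite set, and $\M$ is bounded on $L^p$. \hfill$\Box$

\end{document}
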